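\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
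\numberwithin{equation}{section}

\begin{document}

\title{Hydrodynamic limit of a quantum anharmonic crystal\\ at zero temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the equations of nonlinear elastodynamics from the Schr\"odinger dynamics of an anharmonic crystal, in any dimension and under the Euler scaling. In dimension one, this gives the isentropic Euler equations for a quantum Fermi--Pasta--Ulam--Tsingou chain.

The initial state has vanishing thermal energy per site, and the Hessian of the interaction lies within a small, fixed distance of the identity. Neither the interaction nor Planck's constant depends on the scale. No noise is added and no ergodicity is assumed. Convergence holds with an algebraic rate for as long as the macroscopic solution is smooth.

The two dynamics are compared through a relative action. Because of zero-point fluctuations, this quantity does not control the stress linearly at a fixed time. We prove that it does so up to a time derivative and a logarithmic factor, by a multiscale construction that alternates the ground-state diffusion with an infimal convolution.
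\end{abstract}

\section{Introduction}
For integers $d,n\ge1$ and $N\ge64$, with $h=1/N$ and $\Lambda=(\Z/N\Z)^d$, we study the Cauchy problem for the quantum anharmonic crystal
\begin{equation}\label{QAC}\tag{QAC}
ih\,\partial_t\Psi=H\Psi,\qquad H=\frac12\sum_{x\in\Lambda}|p_x|^2+\sum_{x\in\Lambda}V(\nabla q_x),\qquad \Psi(0)=\Psi_0 .
\end{equation}
Here $q_x\in\R^n$ is the displacement of the atom $x$, and $\nabla q_x=(q_{x+e_i}-q_x)_{1\le i\le d}\in\M:=\R^{n\times d}$ is the strain. The center of mass is removed, so that $\Psi(t)$ is a unit vector of $L^2(\X)$, where $\X=\{q:\sum_xq_x=0\}$, and $p$ is $-i$ times the gradient on $\X$. The factor $h$ only expresses that $t$ is the macroscopic time; the operator $p$ contains no small parameter. We assume that $V\in C^\infty(\M;\R)$ has bounded derivatives of every order at least two, and that
\begin{equation}\label{eq:V}
\sup_{F\in\M}|V''(F)-\mathrm{Id}|\le g,
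\end{equation}
in operator norm, for a constant $g\le 1/4$ independent of $N$.

Write $\av{\cdot}$ for the expectation in the state $\Psi(t)$. The energy $\av{H}$ is constant in time, and strain and momentum obey the local conservation laws
\begin{equation}\label{eq:ehrenfest}
h\frac{d}{dt}\av{\nabla q}=\nabla\av{p},\qquad h\frac{d}{dt}\av{p}=-\nabla^*\av{V'(\nabla q)} .
\end{equation}
Unless $V$ is quadratic, this system is not closed. Hydrodynamics closes it by postulating that the stress $\av{V'(\nabla q)}$ takes its equilibrium value. At zero temperature, that value is the derivative of the stored energy
\begin{equation}\label{eq:sigma}
\sigma(F)=\lim_{N\to\infty}h^d\big(E_N(F)-E_N(0)\big),
\end{equation}
where $E_N(F)$ is the lowest eigenvalue of $\frac12\sum_x|p_x|^2+\sum_xV(F+\nabla q_x)$. The macroscopic displacement $u:[0,T]\times\T^d\to\R^n$ should therefore solve the system of nonlinear elastodynamics
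\begin{equation}\label{NE}\tag{NE}
\partial_{tt}u=\dv_y\sigma'(\nabla_yu).
\end{equation}
When $d=n=1$, these are the isentropic Euler equations in Lagrangian coordinates, with pressure $-\sigma'$.

For small $g$, the limit \eqref{eq:sigma} exists, $\sigma$ is uniformly convex and of class $C^{d+5}$, and \eqref{NE} has local classical solutions; see Proposition~\ref{prop:lda} and Corollary~\ref{cor:wp}. The function $\sigma$ includes the zero-point energy of the interacting crystal. Jensen's inequality and a Gaussian trial state give $V(F)\le h^dE_N(F)\le V(F)+C$, so $\sigma-V$ is bounded. In particular, \eqref{NE} is nonlinear when $V''(F)=1+g\tanh F$ with $g>0$.

\subsection{Main result}
Let $u\in C^3([0,T]\times\T^d)$ solve \eqref{NE}, with $\int_{\T^d}\partial_tu=0$. Let $\bar q(t)$ and $\bar p(t)$ be the orthogonal projections on $\X$ of $x\mapsto h^{-1}u(t,hx)$ and $x\mapsto\partial_tu(t,hx)$, and set
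\[
A(t)=\nabla\bar q(t),\qquad G(t)=\partial_tA(t)=h^{-1}\nabla\bar p(t).
\]
We measure the distance between $\Psi$ and $u$ by the \emph{relative action}
\begin{equation}\label{eq:H}
\cH(t)=h^d\Big\langle\sum_x\Big[\frac12|p_x-\bar p_x|^2+V(\nabla q_x)-\sigma(A_x)-\sigma'(A_x)\cdot(\nabla q_x-A_x)\Big]-E_N(0)\Big\rangle .
\end{equation}
Finally, $(\cA_\ell f)_x$ denotes the average of $f$ over the cube $x+\{0,\dots,\ell-1\}^d$.

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
There is $g_0=g_0(d,n)>0$ such that the following holds if $g\le g_0$. Let $u$ be as above, let $h^{1/32}\le\eta\le1$, and let $\Psi$ be a finite-energy solution of \eqref{QAC} with $\cH(0)\le\eta$. Then
\begin{equation}\label{eq:main1}
\sup_{0\le t\le T}|\cH(t)|\le\eta_*:=C\eta\exp\Big(C\sqrt{\log(2/\eta)}\Big),
\end{equation}
and, for all $0\le t\le T$ and $1\le\ell\le N$,
\begin{equation}\label{eq:main2}
h^d\sum_x\Big\langle|(\cA_\ell p)_x-\partial_tu(t,hx)|^2+|(\cA_\ell\nabla q)_x-\nabla_yu(t,hx)|^2\Big\rangle\le C\big(\eta_*+\ell^{-d}+h^2\ell^2\big).
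\end{equation}
The constant $C$ depends only on $d,n,V,u$ and $T$.
\end{theorem}

Since $\eta_*\le C_\varepsilon\eta^{1-\varepsilon}$ for each $\varepsilon>0$, the empirical velocity and strain converge in mean square whenever $\cH(0)\to0$ and $1\ll\ell\ll N$. Such data are easy to prepare. Take the ground state of the crystal under the static load $-\sum_x\sigma'(A_x(0))\cdot\nabla q_x$, and give it the velocity $\bar p(0)$. This state minimizes $\cH(0)$, so $\cH(0)\le Ch^{3/8}$ by Proposition~\ref{prop:coercive}.

Our starting point is the discrete action strategy of Tapia-Mandiola \cite{TM}. There, a conservative finite-difference scheme is compared with a smooth solution through the first-order Taylor remainder of a conserved action. The remainder is coercive, its increments obey an exact identity, and the residual is summed by parts in time. No derivative of the discrete solution beyond the energy level is needed. We regard \eqref{QAC} as a conservative scheme for \eqref{NE}. With $\cS(q,p)=\sum_x\big(\frac12|p_x|^2+\sigma(\nabla q_x)\big)$, formula \eqref{eq:H} is indeed a Taylor remainder:
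\begin{equation}\label{eq:taylor}
N^d\cH=\av{H}-E_N(0)-\cS(\bar q,\bar p)-D\cS(\bar q,\bar p)\big[\av{q}-\bar q,\av{p}-\bar p\big].
\end{equation}
Its time derivative equals, up to $O(h)$, the relative stress
\[
\cF(t)=h^d\sum_xG_x\cdot\big\langle V'(\nabla q_x)-\sigma'(A_x)-\sigma''(A_x)(\nabla q_x-A_x)\big\rangle .
\]

At this point a new difficulty appears. Squeezing a ground state by an amount $\varepsilon$ costs an energy of order $\varepsilon^2$, but generally changes the stress by an amount of order $\varepsilon$. At a fixed time one can thus expect only $|\cF|\lesssim|\cH|^{1/2}$, which does not keep $\cH$ small. We show that the offending part of the stress is a time derivative, and obtain the following estimate.

\begin{proposition}\label{prop:key}
Under the assumptions of Theorem~\ref{thm:main}, for all $0\le t\le T$,
\[
\Big|\int_0^t\cF(t')\,dt'\Big|\le C\sqrt{\log(2/\eta)}\,\Big(\eta+\int_0^t|\cH(t')|\,dt'\Big).
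\]
\end{proposition}

This inequality takes the place of the ergodic hypothesis, and Gronwall's lemma then gives \eqref{eq:main1}.

\begin{remark}
We do not treat positive temperature, strongly anharmonic or nonconvex interactions, or times beyond the first shock. Derivatives of $V$ of order three and higher need not be small. We have not optimized the exponent $1/32$.
\end{remark}

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects facts on ground states and their diffusions. Section~\ref{sec:local} constructs the local equilibria and shows that $\cH$ is coercive. The decomposition of the stress, which is the core of the argument, occupies Section~\ref{sec:consistency}. Proposition~\ref{prop:key} and Theorem~\ref{thm:main} are proved in Section~\ref{sec:convergence}. The appendices contain the regularity of $\sigma$ and the proofs of two auxiliary lemmas.

\subsection{State of the art}
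Deriving the Euler equations from a fixed interacting Hamiltonian is a long-standing open problem; see \cite{Spohn} and the recent notes \cite{Sethuraman}. The relative entropy method \cite{Yau} reduces it to a classification of the stationary states of the infinite system. In \cite{OVY} for particles, and in \cite{BEO} for anharmonic chains, this classification is obtained by adding a conservative noise. For quantum dynamics, Nachtergaele and Yau \cite{NY} derived the Euler equations for fermions, assuming ergodicity and certain cutoff conditions.

Unconditional results are available for solvable systems, such as hard rods \cite{BDS} and disordered harmonic chains, both classical \cite{BHO} and quantum \cite{Hannani}. The last work is the closest to ours in its setting. It allows a positive temperature, but its microscopic and macroscopic equations are linear. Nonlinear limits are also known when a further parameter vanishes, as in the mean-field and semiclassical regimes of \cite{GP,CSWZ} or the dilute regime of \cite{DHM}. For classical crystals at zero temperature there are no fluctuations, $\sigma$ reduces to $V$, and the limit is the Cauchy--Born rule justified in \cite{EM,BLL,OT}.

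We are not aware of an earlier unconditional Euler limit for a quantum anharmonic lattice with fixed interaction and fixed Planck constant. We do not classify its stationary states. We only prove that their stress is controlled by their excess energy.

Several of our tools have known origins. Relative energies go back to Dafermos \cite{Dafermos} and DiPerna \cite{DiPerna}. Removing part of a current as a time derivative is the principle of Varadhan's nongradient method \cite{Varadhan}. It also underlies many-body adiabatic theory \cite{BDF}, which requires a spectral gap; the gap of our crystal is of order $h$. Log-concavity of ground states is due to Brascamp and Lieb \cite{BL}. Our couplings are modeled on those of Funaki and Spohn \cite{FS}, and the forward--backward equation in Lemma~\ref{lem:integral} reflects the control formulation of quantum mechanics \cite{GM}. We estimate it by the perturbation argument of Meyers \cite{Meyers}, in norms built from Whitney averages as in \cite{AA,BM}. The new step is the iteration in Section~\ref{sec:consistency}.

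\subsection{Notation}
We write $a\lesssim b$ for $a\le Cb$, where $C$ does not depend on $N$, on $\eta$, on the scale parameters or on the state. A constant is \emph{universal} if it depends only on $d$ and $n$. For functions on $\Lambda$, $(\cdot,\cdot)$ and $\norm{\cdot}$ are the Euclidean product and norm, $(\cdot,\cdot)_h=h^d(\cdot,\cdot)$, and $\norm{\cdot}_h=h^{d/2}\norm{\cdot}$. The norm $\norm{\cdot}_1$ is the sum of the absolute values of all components, and $|x|$ is the sup-distance from $x$ to $0$ in $\Lambda$.

The gradient and Laplacian on $\X$ are $D$ and $\Delta$. For a continuous function $R$ on $\X$ and a nonnegative matrix $Q$, we write $|D^2R|\le Q$ if
\[
|R(q+\xi)+R(q-\xi)-2R(q)|\le(\xi,Q\xi)\quad\text{for all }q,\xi .
\]
Convolutions of such a function with even mollifiers satisfy the same bound and converge uniformly.

A \emph{state} is a normalized Schwartz function $\Phi$ on $\X$. We denote expectations in $\Phi$ by $\av{\cdot}_\Phi$ and set $e(\Phi)=\av{\norm{p}_h^2+\norm{\nabla q}_h^2}_\Phi$. For $H$, and for its variants with a shifted strain or a linear term, the Schwartz space is the intersection of the domains of all powers. It thus contains the eigenfunctions and is preserved by the flow.

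\paragraph{Discrete operators.}
Let $\nabla^*$ be the adjoint of $\nabla$. The operator $\omega=(\nabla^*\nabla)^{1/2}$ is invertible on $\X$, and $\norm{\omega\xi}=\norm{\nabla\xi}\le2\sqrt d\norm{\xi}$. For $s\ge1$, the operator $\omega_s=\omega(1+s^2\omega^2)^{-1/2}$ satisfies
\begin{equation}\label{eq:omegas}
cs^{-2}\omega^2\le\omega_s^2\le\omega^2,\qquad\omega_s^2\le\frac{\omega}{2s}.
\end{equation}
We also set $U(F)=V(F)-|F|^2/2$, so that $|U''|\le g$.

\section{Preliminaries}\label{sec:prelim}
A smooth function $\cV$ on $\X$ is \emph{admissible} if $\omega^2/4\le D^2\cV\le4\omega^2$. The lowest eigenvalue $E$ of $-\frac12\Delta+\cV$ is then simple, with a smooth normalized eigenfunction $\Omega=e^{-W}$. We set
\[
\mu=\Omega^2dq,\qquad K=-\tfrac12\Delta+\cV-E,\qquad L=\tfrac12\Delta-(DW,D).
\]
The eigenvalue equation $\frac12\Delta W-\frac12\norm{DW}^2+\cV=E$ gives
\begin{equation}\label{eq:gs}
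\av{K}_\Phi=\frac12\int\norm{D\Phi+\Phi DW}^2dq,\qquad L(DW)=-D\cV .
\end{equation}

\begin{lemma}[Log-concavity]\label{lem:BL}
We have $\omega/2\le D^2W\le2\omega$. The covariance of $\mu$ is at most $\omega^{-1}$. If $|f(q+\xi)-f(q)|\le(\xi,\omega\xi)^{1/2}$ for all $q,\xi$, then $\mu(|f-\mu(f)|\ge y)\le2e^{-y^2/2}$.
\end{lemma}
\begin{proof}
We recall the argument of \cite{BL}. Let $\Omega_a=e^{-a(q,\omega q)/2}$ and $\cV_a=\cV-a^2\norm{\omega q}^2/2$. By the Feynman--Kac formula, $e^{-tK}\Omega_a/\Omega_a$ is proportional to
\[
\E\exp\Big(-\int_0^t\cV_a(e^{-as\omega}q+Z_s)\,ds\Big),
\]
where $Z$ is a Gaussian process that does not depend on $q$. This function is log-concave for $a=1/2$, by Pr\'ekopa's theorem, and log-convex for $a=2$, by H\"older's inequality. Letting $t\to\infty$ bounds $D^2W$. Since $D^2(2W)\ge\omega$, the other claims are the Brascamp--Lieb variance inequality and Gaussian concentration for uniformly log-concave measures \cite{BGL}.
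\end{proof}

Let $B$ be a standard Brownian motion in $\X$. The semigroup $P_t=e^{tL}$ is that of the diffusion $X$ defined by the first equation below. The second one follows from It\^o's formula and \eqref{eq:gs}:
\begin{equation}\label{eq:sde}
dX=Y\,dt+dB,\quad Y:=-DW(X);\qquad dY=D\cV(X)\,dt-D^2W(X)\,dB .
\end{equation}
Since $W$ is uniformly convex, the distance between two solutions driven by the same $B$ decreases. For fixed $N$, the moments of $X_t$ are bounded in time and its law converges to $\mu$. Taking $X$ stationary gives $\mu(D\cV)=0$. We denote by $\Eb f$ the limit of $t^{-1}\int_0^t\E f$ along a sequence $t\to\infty$ for which the averages under consideration converge.

\begin{lemma}[Static bound]\label{lem:static}
Suppose that $\frac34\omega^2\le D^2\cV\le\frac54\omega^2$. If $Q\ge0$ is a function with $|D^2Q|\le M\omega^2$, then $\av{Q}_\Phi\le3\mu(Q)+4M\av{K}_\Phi$ for every state $\Phi$.
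\end{lemma}
\begin{proof}
We may assume that $Q$ is smooth. Taylor's formula and $Q\ge0$ give $(DQ,\xi)^2\le2MQ\norm{\nabla\xi}^2$. Let $\theta=1/(4M)$. The potential $\cV'=\cV-\theta Q$ is admissible, with $D^2\cV'\ge\omega^2/2$. Take stationary diffusions $X,X'$ for $\cV,\cV'$, driven by the same $B$, and let $\xi=X-X'$. By \eqref{eq:sde},
\[
\frac d{dt}\E(Y-Y',\xi)=\E\norm{Y-Y'}^2+\E\big(D\cV'(X)-D\cV'(X')+\theta DQ(X),\xi\big).
\]
The left side is the derivative of a bounded function, so its time average vanishes. Therefore $\frac12\Eb\norm{\nabla\xi}^2\le\theta(2M\mu(Q))^{1/2}(\Eb\norm{\nabla\xi}^2)^{1/2}$, that is, $M\Eb\norm{\nabla\xi}^2\le\mu(Q)/2$. Since $Q(X')\le2Q(X)+M\norm{\nabla\xi}^2$, we get $\mu'(Q)\le3\mu(Q)$. The lowest eigenvalue of $K-\theta Q$ is $\av{K}_{\Omega'}-\theta\mu'(Q)\ge-3\theta\mu(Q)$, which is the claim.
\end{proof}

For a smooth real function $\varphi$ with $D\varphi$ and $D^2\varphi$ bounded, consider the symmetric operator
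\[
J_\varphi=(D\varphi,p)-\tfrac i2\Delta\varphi .
\]
Commutators are understood as quadratic forms on states. We have $\av{J_\varphi}_\Phi=\operatorname{Re}\av{(D\varphi,p)}_\Phi$, and $i[f,J_\varphi]=-(Df,D\varphi)$ for a function $f$ of $q$.

\begin{lemma}[Virial identity]\label{lem:virial}
If $L^2\varphi$ has polynomial growth, then, with $a=D\Phi+\Phi DW$,
\[
\av{L^2\varphi+i[K,J_\varphi]}_\Phi=\int D^2\varphi(a,\bar a)\,dq .
\]
In particular, the left side is at most $2M\av{K}_\Phi$ in absolute value if $|D^2\varphi|\le M\,\mathrm{Id}$.
\end{lemma}

The computation is in Appendix~\ref{app:aux}. To study how $X$ depends on its starting point, we use the following operator on $\M$-valued processes indexed by $[0,\infty)\times\Lambda$:
\begin{equation}\label{eq:T}
\cT f(t)=\int_0^t\nabla e^{-(t-t')\omega}\,\E_{t'}\int_{t'}^\infty e^{-(t''-t')\omega}\nabla^*f(t'')\,dt''\,dt' .
\end{equation}
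Here $\E_t$ is the conditional expectation given $(B_{t'})_{t'\le t}$.

\begin{lemma}[Integral equation]\label{lem:integral}
Let $\cV(q)=\sum_xV(A_x+\nabla q_x)-(b,q)$, with $A:\Lambda\to\M$ and $b\in\X$. If $X_0=q$, then $r=\nabla X$ satisfies
\begin{equation}\label{eq:integral}
r(t)=\nabla e^{-t\omega}q+r^0(t)-\cT[U'(A+r)](t),
\end{equation}
where $r^0$ depends only on $B$ and on $\nabla^*A-b$.
\end{lemma}
\begin{proof}
Let $f=\nabla^*U'(A+r)+\nabla^*A-b$, so that $D\cV(X)=\omega^2X+f$. By \eqref{eq:sde}, $Z=Y+\omega X$ has drift $\omega Z+f$. Since $Z$ is bounded in $L^2$, we have $Z_t=-\E_t\int_t^\infty e^{-(t'-t)\omega}f(t')\,dt'$. Now apply Duhamel's formula to $dX=(Z-\omega X)\,dt+dB$.
\end{proof}

Let $I_0=[0,1)$ and $I_j=[2^{j-1},2^j)$ for $j\ge1$. Let $f_{j,p}(x)$ be the $p$-th root of the average of $\E|f(t,y)|^p$ over $t\in I_j$ and $|y-x|\le2^j$. We set
\[
\norm{f}_{j,m,p}=\norm{f_{j,p}}_{\ell^m(\Lambda)},\qquad\gamma_l=\begin{cases}4^{-l},&l\ge0,\\2^{l},&l<0.\end{cases}
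\]

\begin{lemma}[Estimate across scales]\label{lem:whitney}
For $1<p<\infty$ and $1\le m\le\infty$,
\[
\norm{\cT f}_{j,m,p}\le C(p,d,n)\sum_{i\ge0}\gamma_{j-i}\norm{f}_{i,m,p}.
\]
\end{lemma}
This lemma is also proved in Appendix~\ref{app:aux}.

\section{Formulation of the local equilibrium}\label{sec:local}
For any $A:\Lambda\to\M$, let $H_A=\frac12\norm{p}^2+\sum_xV(A_x+\nabla q_x)$. The lowest eigenvalue of $H_A-(b,q)$ is a differentiable function of $b\in\X$. It tends to $-\infty$ as $|b|\to\infty$, as one sees by translating a trial state. At a maximum point, the Hellmann--Feynman formula shows that the ground state $\Omega_A$ satisfies $\av{q}_{\Omega_A}=0$. Thus $\Omega_A$ is, up to a phase, the unique minimizer in
\[
E_N(A)=\min\{\av{H_A}_\Phi:\av{q}_\Phi=0\}.
\]
Let $\mu_A=\Omega_A^2dq$, and define the mean stress $S_x(A)=\mu_A(V'(A_x+\nabla q_x))$. The identity $\mu(D\cV)=0$ gives $b=\nabla^*S(A)$, so the operator $K$ of Section~\ref{sec:prelim} becomes
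\begin{equation}\label{eq:KA}
K_A=H_A-(S(A),\nabla q)-E_N(A)\ge0 .
\end{equation}
Since $\av{\norm{p}^2}_{\Omega_A}=\frac12\mu_A(\Delta W)$, Lemma~\ref{lem:BL} bounds $e(\Omega_A)$ by a universal constant. Using $\Omega_A$ as a trial state, we also obtain
\begin{equation}\label{eq:trial}
E_N(A')\le E_N(A)+(S(A),A'-A)+\norm{A'-A}^2 .
\end{equation}
If $A\equiv F$ is constant, translation invariance gives $b=0$. The notation then agrees with \eqref{eq:sigma}, and $S_x(F)=:s_N(F)$ does not depend on $x$. From now on $g$ is small enough for Lemma~\ref{lem:reg}, whose proof uses only Section~\ref{sec:prelim}.

\subsection{Existence of the stored energy}
\begin{lemma}[Locality]\label{lem:local}
Let $N'\ge N$, $1\le\ell\le N/8$, $x_0\in\Lambda$ and $F\in\M$. Then
\[
\sum_{|x-x_0|\le\ell}|S_x(A)-s_{N'}(F)|^2\lesssim\sum_{|x-x_0|\le3\ell}|A_x-F|^2+\ell^{d-3/2}.
\]
\end{lemma}
\begin{proof}
View the cube $|x-x_0|\le3\ell$ as a subset of both tori. Let $X$ and $X'$ be the stationary diffusions for $A$ and $F$. We drive them by the mean-zero projections of standard Brownian motions that coincide on this cube. Choose $0\le\zeta\le1$, equal to $1$ for $|x-x_0|\le\ell$ and to $0$ for $|x-x_0|\ge2\ell$, with $|\nabla\zeta|\lesssim1/\ell$. Let $\Pi$ subtract the average with weight $\zeta^2$, and set $\xi=\Pi(X-X')$ on the cube. Then $\partial_t\xi=\Pi(Y-Y')$ and $\E\xi=0$.

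The function $f=\delta_x-\delta_y$ is the divergence of a unit flow along a path, so $(f,\omega^{-1}f)\le\norm{f}\norm{\omega^{-1}f}\lesssim|x-y|^{1/2}$. By Lemma~\ref{lem:BL}, $\E|\xi_x|^2\lesssim\ell^{1/2}$ on the cube.

Let $\Theta=V'(A+\nabla X)-V'(F+\nabla X')$. From \eqref{eq:sde},
\[
\frac d{dt}\E(Y-Y',\zeta^2\xi)=\E\norm{\zeta\,\Pi(Y-Y')}^2+\E(\Theta,\nabla(\zeta^2\xi)),
\]
because the deterministic force $b$ is tested against $\zeta^2\E\xi=0$. Hence $\Eb(\Theta,\nabla(\zeta^2\xi))\le0$. Pointwise,
\[
\Theta\cdot\nabla\xi\ge\tfrac12|\nabla\xi|^2-C|A-F|^2,\qquad|\Theta|\lesssim|\nabla\xi|+|A-F|,\qquad|\nabla(\zeta^2)|\lesssim\zeta\ell^{-1}+\ell^{-2}.
\]
The product rule and Young's inequality now give
\[
\Eb\norm{\zeta\Theta}^2\lesssim\sum_{|x-x_0|\le3\ell}\big(|A_x-F|^2+\ell^{-2}\,\Eb|\xi_x|^2\big).
\]
It remains to observe that $\E\Theta_x=S_x(A)-s_{N'}(F)$.
\end{proof}

\begin{proposition}[Local density approximation]\label{prop:lda}
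The limit \eqref{eq:sigma} exists. It satisfies $\sigma\in C^{d+5}$ and $|\sigma''-\mathrm{Id}|\le2g$, and $\sigma'''$ is bounded. If $\norm{\nabla A}_h\le\varepsilon$ with $h\le\varepsilon\le1$, then
\begin{gather}
\norm{S(A)-\sigma'(A)}_h+\norm{\nabla^*S(A)}_h\lesssim\varepsilon^{3/8},\label{eq:lda1}\\
h^d\Big|E_N(A)-E_N(0)-\sum_x\sigma(A_x)\Big|\lesssim\varepsilon^{3/8}\norm{A}_h .\label{eq:lda2}
\end{gather}
\end{proposition}
\begin{proof}
Lemma~\ref{lem:local} with $A\equiv F$ shows that $s_N$ converges uniformly. Each $s_N$ is continuous by Lemma~\ref{lem:reg}. Applying \eqref{eq:trial} in both directions shows that it is the gradient of $F\mapsto h^dE_N(F)$. Thus $\sigma$ exists and $\sigma'=\lim s_N$. The bounds of Lemma~\ref{lem:reg} pass to the limit and give the stated regularity.

Next let $N'\to\infty$ in Lemma~\ref{lem:local}, take $F=A_{x_0}$, and sum over $x_0$. Since $\sigma'$ is Lipschitz, we find $\norm{S(A)-\sigma'(A)}_h\lesssim\ell\varepsilon+\ell^{-3/4}$. The choice $\ell=\lfloor\varepsilon^{-1/2}\rfloor$ and the bound $\norm{\nabla^*\sigma'(A)}_h\lesssim\varepsilon$ prove \eqref{eq:lda1}. For \eqref{eq:lda2}, apply \eqref{eq:trial} in both directions to $kA/m$ and $(k+1)A/m$, use \eqref{eq:lda1}, sum over $0\le k<m$, and let $m\to\infty$.
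\end{proof}

\subsection{Coercivity}
Fix a constant $C_*$, and let $N$ be large. We call $A:\Lambda\to\M$ \emph{regular} if $|A|\le C_*$ and $|\nabla A|\le C_*h$, and we call a state \emph{bounded} if $e(\Phi)\le C_*$. We take $C_*$ so large that $\Omega_{A'}(\cdot-\xi)$ is bounded for every $A'$ and every $\xi$ with $\norm{\nabla\xi}_h\le1$. Constants may now depend on $C_*$. Define
\[
\cH_A(\Phi)=h^d\Big\langle H_A-E_N(0)-\sum_x\sigma(A_x)-(\sigma'(A),\nabla q)\Big\rangle_\Phi .
\]

\begin{proposition}[Coercivity]\label{prop:coercive}
If $A$ is regular and $\Phi$ is bounded, then, for $1\le\ell\le N$,
\begin{gather}
|\cH_A(\Phi)-h^d\av{K_A}_\Phi|\lesssim h^{3/8},\label{eq:coer1}\\
\av{\norm{\cA_\ell p}_h^2+\norm{\cA_\ell\nabla q}_h^2}_\Phi\lesssim h^d\av{K_A}_\Phi+\ell^{-d}.\label{eq:coer2}
\end{gather}
\end{proposition}
\begin{proof}
The first bound follows from \eqref{eq:KA}, \eqref{eq:lda1} and \eqref{eq:lda2}. For the second, note that $\tr(\cA_\ell\,\omega\,\cA_\ell^*)\lesssim N^d\ell^{-d}$. Lemmas~\ref{lem:BL} and~\ref{lem:static}, with $Q=\norm{\cA_\ell\nabla q}^2$, then bound the strain. For the momentum, an integration by parts in \eqref{eq:gs} gives
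\[
2\av{K_A}_\Phi\ge\int\norm{\cA_\ell(D\Phi+\Phi DW)}^2dq=\big\langle\norm{\cA_\ell p}^2+\norm{\cA_\ell DW}^2-\tr(\cA_\ell D^2W\cA_\ell^*)\big\rangle_\Phi,
\]
and $D^2W\le2\omega$.
\end{proof}

\section{Consistency}\label{sec:consistency}
In this section $\mu$, $K$, $L$ and $P_t$ are those of $\Omega_A$. By Lemma~\ref{lem:virial}, an observable of the form $L^2\varphi$ is a time derivative up to an error $2\sup|D^2\varphi|\,\av{K}$. We therefore wish to invert $L^2$ on the stress.

The next lemma does so up to a time scale $s$, but loses a factor $s^\kappa$, which Gronwall's lemma could not absorb. However, the loss multiplies only the \emph{first} derivative of the observable. The lemma after it shows that this derivative can be made small by modifying the remainder on configurations that are very unlikely under $\mu$. We then alternate the two operations.

\begin{lemma}[Smoothing]\label{lem:smooth}
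There is a universal constant $C_0\ge1$ with the following property. Let $0<\kappa\le1/2$, and let $g$ be small in terms of $\kappa,d,n$. Suppose that $R$ is smooth and
\begin{equation}\label{eq:class}
|D^2R|\le M\omega^2,\qquad|R(q+\xi)-R(q)|\le\lambda\norm{\nabla\xi}_1 .
\end{equation}
For every $s\ge1$ there are smooth functions $\varphi$ and $R'$ such that $R=L^2\varphi+R'$ and, with $M'=C_0M+C_\kappa\lambda s^\kappa$,
\[
|D^2\varphi|\le M'\,\mathrm{Id},\qquad|D^2R'|\le M'\omega_s^2,\qquad\norm{D\varphi}_h\lesssim\lambda s^2,\qquad\norm{\omega^{-1}DR'}_h\lesssim\lambda .
\]
Here $C_\kappa$ depends only on $\kappa,d,n$ and $V$.
\end{lemma}
\begin{proof}
Fix a smooth function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $k(t)=t\chi(t/s)$ and
\[
\varphi=\int_0^\infty k(t)P_tR\,dt,\qquad R'=-\int_s^{2s}k''(t)P_tR\,dt .
\]
The spectral theorem in $L^2(\mu)$ and two integrations by parts give $L^2\varphi=R-R'$. The function $R'$ lies in the domain of every power of $L$, so $R'$ and $\varphi$ are smooth by elliptic regularity.

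Let $X,X^\pm$ be the diffusions started at $q,q\pm\xi$ and driven by the same $B$. Denote their strains by $r,r^\pm$, and set
\[
w=r^+-r^-,\qquad z=r^++r^--2r,\qquad\alpha_j=\norm{w}_{j,2,4},\qquad\beta_j=\norm{z}_{j,1,2}.
\]
Both sequences are bounded, since $\norm{X^\pm-X}\le\norm{\xi}$. Comparing with the midpoint of $X^+$ and $X^-$, we find
\begin{align}
|R(X^+)+R(X^-)-2R(X)|&\le M\norm{w}^2+\lambda\norm{z}_1,\label{eq:secR}\\
|U'(A+r^+)+U'(A+r^-)-2U'(A+r)|&\le g|z|+C|w|^2.\notag
\end{align}
Let $a_j=\norm{\nabla e^{-t\omega}\xi}_{j,2,4}$, and extend all sequences by zero to $j<0$. Equation \eqref{eq:integral} and Lemma~\ref{lem:whitney} give, with $C_1$ universal,
\[
\alpha\le2a+C_1g\,\gamma*\alpha,\qquad\beta\le C\,\gamma*\alpha^2+C_1g\,\gamma*\beta .
\]
Define $\Gamma_l=2^{-(2-\kappa)l}$ for $l\ge0$ and $\Gamma_l=2^{l/2}$ for $l<0$. Since $\Gamma_{l-i}\le\Gamma_l\max(2^{(2-\kappa)i},2^{-i/2})$, we have $\gamma*\Gamma\le C(\kappa)\Gamma$. We take $g$ so small that $C_1g\,\gamma*\Gamma\le\Gamma/2$. Iterating the two inequalities then yields
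\begin{equation}\label{eq:neumann}
\alpha\le4\,\Gamma*a,\qquad\beta\le C_\kappa\,\Gamma*\alpha^2 .
\end{equation}

\paragraph{First differences.}
All constants in this step are universal. Apply the one-dimensional Sobolev inequality in each of the $d+1$ variables of the box $I_j\times\{|y-x|\le2^j\}$, and sum over $x$. This gives
\[
a_j^2\lesssim\frac1{|I_j|}\int_{I_j}\norm{(1+2^j\omega)^{d+1}\omega e^{-t\omega}\xi}^2dt\lesssim\big(\xi,\omega^2(1+2^j\omega)^{-4}\xi\big).
\]
Since $\kappa\le1/2$, \eqref{eq:neumann} and the Cauchy--Schwarz inequality imply
\begin{equation}\label{eq:alpha}
\alpha_j^2\lesssim\sum_{i\le j}2^{-5(j-i)/2}a_i^2+\sum_{i>j}2^{-(i-j)/2}a_i^2\lesssim\big(\xi,\omega^2(1+2^j\omega)^{-5/2}\xi\big).
\end{equation}
The last step sums geometric series for each eigenvalue of $\omega$.

\paragraph{Second differences.}
Insert \eqref{eq:alpha} in \eqref{eq:neumann}. As $5/2>2-\kappa$ and $\omega$ is bounded, we obtain in the same way
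\begin{equation}\label{eq:beta}
\beta_j\le C_\kappa\big(\xi,\omega^2(1+2^j\omega)^{-2+\kappa}\xi\big)\le C_\kappa2^{j\kappa}\norm{\omega_{2^j}\xi}^2 .
\end{equation}
By \eqref{eq:secR} and Jensen's inequality, the average over $I_j$ of the absolute value of the second difference of $P_tR$ is at most $M\alpha_j^2+C\lambda\beta_j$. From \eqref{eq:alpha} and \eqref{eq:beta},
\[
\sum_j4^j\alpha_j^2\lesssim\norm{\xi}^2,\qquad\sum_{2^j\le4s}4^j\beta_j\le C_\kappa s^\kappa\norm{\xi}^2,
\]
where the first constant is universal. Since $|k(t)|\lesssim t$, this bounds $D^2\varphi$. Since $|k''|\lesssim1/s$, the same estimates with $s\le2^j\le4s$ bound $D^2R'$.

Finally, $|R(X^+)-R(X^-)|\lesssim\lambda N^{d/2}\norm{w}$. The bound $\norm{w}\lesssim\norm{\xi}$ gives the estimate of $D\varphi$, and $\alpha_j\lesssim\norm{\omega\xi}$ gives that of $DR'$.
\end{proof}

\begin{lemma}[Truncation]\label{lem:trunc}
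Let $R$ be smooth, with $|D^2R|\le M\omega_s^2$, $\mu(R)=0$ and $\mu(DR)=0$. For every state $\Phi$,
\begin{equation}\label{eq:last}
\av{|R|}_\Phi\lesssim M\big(\av{K}_\Phi+s^{-1}N^d\big).
\end{equation}
Moreover, there is a smooth function $\widetilde R$, satisfying \eqref{eq:class} with constants $3M$ and $2Ms^{-1/4}$, such that
\begin{equation}\label{eq:trunc}
\av{|R-\widetilde R|}_\Phi\lesssim M\big(\av{K}_\Phi+se^{-\sqrt s/9}N^d\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $Q=\norm{\omega_sq}^2$. Recall that $\mu(q)=0$, so $\mu(Q)\lesssim N^d/s$ by Lemma~\ref{lem:BL} and \eqref{eq:omegas}. Expand $R(q)$ around $q'$ and average over $q'$ with law $\mu$. This gives $|R-c|\le\frac M2(Q+\mu(Q))$ for a constant $c$, and averaging again gives $|c|\le M\mu(Q)$. Lemma~\ref{lem:static} now proves \eqref{eq:last}.

Write $R=(R+MQ)-MQ$, and let $f$ be either $R+MQ$ or $MQ$. Then $M\omega_s^2\le D^2f\le3M\omega_s^2$ and $\mu(Df)=0$. With $\lambda=Ms^{-1/4}$, define the infimal convolution
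\[
\widetilde f(q)=\min_{\zeta\in\X}\big(f(q-\zeta)+\lambda\norm{\nabla\zeta}_1\big).
\]
This function is convex, is at most $f$, and is $\lambda$-Lipschitz for $\norm{\nabla\cdot}_1$. Using at $q\pm\xi$ the $\zeta$ that is optimal at $q$, we see that its second differences lie in $[0,3M\norm{\omega\xi}^2]$. In particular, $|D^2(f-\widetilde f)|\le3M\omega^2$.

Set $v=\nabla\omega^{-2}Df$, so that $(Df,\zeta)=(v,\nabla\zeta)$, and denote its scalar components by $v_\iota$. The convexity of $f$ and \eqref{eq:omegas} give
\[
0\le f-\widetilde f\le\sup_\zeta\big[(v,\nabla\zeta)-\lambda\norm{\nabla\zeta}_1-cMs^{-2}\norm{\nabla\zeta}^2\big]\lesssim\frac{s^2}M\sum_\iota(|v_\iota|-\lambda)_+^2 .
\]
Each $v_\iota$ has mean zero. Since $\omega_s\omega^{-2}\nabla^*$ has norm at most one,
\[
|v_\iota(q+\xi)-v_\iota(q)|\le3M\norm{\omega_s\xi}\le3M(2s)^{-1/2}(\xi,\omega\xi)^{1/2}.
\]
Lemma~\ref{lem:BL} gives $\mu(|v_\iota|\ge y)\le2\exp(-sy^2/(9M^2))$, and hence $\mu(f-\widetilde f)\lesssim Mse^{-\sqrt s/9}N^d$. We apply Lemma~\ref{lem:static} to $f-\widetilde f$, and take for $\widetilde R$ a sufficiently fine mollification of the difference of the two functions $\widetilde f$.
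\end{proof}

We now fix the universal constants $\vartheta=(4C_0)^4$ and $\kappa=1/(8\vartheta)$. We choose $g_0\le1/4$ so that Lemmas~\ref{lem:smooth} and~\ref{lem:reg} apply for $g\le g_0$.

\begin{lemma}[Iteration]\label{lem:iter}
Let $|G|\le C_*$, let $\tau$ be larger than a constant $\tau_0$, and set $M=\sqrt{\log\tau}$. There are $c\in\R$, $\psi\in\X$ and a smooth function $\varphi$ with bounded Hessian such that $\norm{\nabla\psi}_h\lesssim M$, $\norm{D\varphi}_h\lesssim M\tau^2$ and, for every state $\Phi$,
\[
\Big|h^d\big\langle(G,V'(A+\nabla q))-(\nabla\psi,\nabla q)+i[K,J_\varphi]\big\rangle_\Phi-c\Big|\lesssim M\big(h^d\av{K}_\Phi+\tau^{-1}\big).
\]
\end{lemma}
\begin{proof}
Let $s_1=(\log\tau)^3$ and $s_{k+1}=\min(s_k^\vartheta,\tau)$, and let $m$ be the first index with $s_m=\tau$. Then $\vartheta^{m-2}\le\log\tau$. The function $\widetilde R_0=(G,V'(A+\nabla q))$ satisfies \eqref{eq:class} with constants of order one.

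Given $\widetilde R_{k-1}$, we apply Lemma~\ref{lem:smooth} at scale $s_k$ and subtract an affine function from the remainder:
\[
\widetilde R_{k-1}=L^2\varphi_k+c_k+(\nabla\psi_k,\nabla q)+R_k,\qquad\mu(R_k)=0,\quad\mu(DR_k)=0 .
\]
If $k<m$, we obtain $\widetilde R_k$ from $R_k$ by Lemma~\ref{lem:trunc}. We claim that $|D^2\varphi_k|\le M_k\,\mathrm{Id}$ and $|D^2R_k|\le M_k\omega_{s_k}^2$, where
\[
M_1=Cs_1^\kappa\lesssim(\log\tau)^{1/4},\qquad M_{k+1}=4C_0M_k .
\]
Indeed, the constant produced by the two lemmas at step $k+1$ is
\[
3C_0M_k+2C_\kappa M_ks_k^{-1/4}s_{k+1}^\kappa\le\big(3C_0+2C_\kappa s_1^{-1/8}\big)M_k\le4C_0M_k,
\]
provided that $\tau_0$ is large. Consequently $\sum_kM_k\lesssim\vartheta^{m/4}M_1\lesssim M$. The first-derivative bounds in Lemma~\ref{lem:smooth} give the stated estimates for $\varphi=\sum_k\varphi_k$ and $\psi=\sum_k\psi_k$. Summing over $k$, we get
\[
\widetilde R_0=L^2\varphi+\sum_kc_k+(\nabla\psi,\nabla q)+\sum_{k<m}(R_k-\widetilde R_k)+R_m .
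\]
We apply Lemma~\ref{lem:virial} to the first term and \eqref{eq:last} to the last one. The terms $R_k-\widetilde R_k$ are bounded by \eqref{eq:trunc}, because $s_ke^{-\sqrt{s_k}/9}\le\tau^{-1}$.
\end{proof}

It remains to identify the affine term with the one predicted by $\sigma$. Define
\[
\cF_{A,G}(\Phi)=\big(G,\av{V'(A+\nabla q)-\sigma'(A)-\sigma''(A)\nabla q}_\Phi\big)_h,\qquad\cC_{A,\varphi}(\Phi)=h^d\av{i[H_A,J_\varphi]}_\Phi .
\]
If $A,A',G,G'$ are regular and $|A-A'|+|G-G'|\le\varepsilon$, then, on bounded states,
\begin{equation}\label{eq:lip}
|\cH_A-\cH_{A'}|+|\cF_{A,G}-\cF_{A',G'}|\lesssim\varepsilon,\qquad|\cC_{A,\varphi}-\cC_{A',\varphi}|\lesssim\varepsilon\sup\norm{D\varphi}_h .
\end{equation}

\begin{proposition}[Consistency of the stress]\label{prop:consistency}
Let $A$ and $G$ be regular, $\tau_0\le\tau\le h^{-1/16}$ and $M=\sqrt{\log\tau}$. There is a smooth function $\varphi$ with bounded Hessian and $\norm{D\varphi}_h\lesssim M\tau^2$ such that, for every bounded state $\Phi$,
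\[
|\cF_{A,G}(\Phi)+\cC_{A,\varphi}(\Phi)|\lesssim M\big(|\cH_A(\Phi)|+\tau^{-1/2}\big).
\]
\end{proposition}
\begin{proof}
We repeatedly use $\tau^2h^{3/16}\le\tau^{-1}$. In Lemma~\ref{lem:iter}, we replace $K_A$ by $H_A$ in the commutator. By \eqref{eq:KA} and \eqref{eq:lda1}, this costs $CM\tau^2h^{3/8}$. We then use \eqref{eq:coer1}, and include the affine part of $\cF_{A,G}$ in $c$ and $\psi$. This keeps $\norm{\nabla\psi}_h\lesssim M$ and gives
\begin{equation}\label{eq:affine}
\big|\cF_{A,G}(\Phi)+\cC_{A,\varphi}(\Phi)-c-(\nabla\psi,\av{\nabla q}_\Phi)_h\big|\lesssim M\big(|\cH_A(\Phi)|+\tau^{-1}\big)
\end{equation}
for all bounded states.

\paragraph{Averaging over translations.}
Inequality \eqref{eq:affine} remains true if $A,G,\varphi,\psi$ are all translated by the same lattice vector $y$. If $|y|\le h^{-1/2}$, then \eqref{eq:lip} allows us to restore the original $A$ and $G$, at the cost $CM\tau^2h^{1/2}$. We average over $y$ in a cube of side $\lfloor h^{-1/2}\rfloor$. We may thus assume that \eqref{eq:affine} holds with the additional bound $\norm{\nabla\nabla\psi}_h\lesssim Mh^{1/2}$.

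\paragraph{Testing on local equilibria.}
Let $0\le\theta\le c_1/M$, with $c_1$ a small constant, and let $a=\theta\nabla\psi$. Then $\norm{a}_h\le1$ and $\norm{\nabla(A+a)}_h\lesssim h^{1/2}$. The state $\Phi_\theta=\Omega_{A+a}(\cdot-\theta\psi)$ is bounded, and
\[
\av{\nabla q}_{\Phi_\theta}=a,\qquad\av{H_A}_{\Phi_\theta}=E_N(A+a),\qquad\av{V'(A+\nabla q)}_{\Phi_\theta}=S(A+a).
\]
Proposition~\ref{prop:lda} and Taylor's formula for $\sigma$ and $\sigma'$ give
\[
|\cH_A(\Phi_\theta)|+|\cF_{A,G}(\Phi_\theta)|\lesssim\norm{a}_h^2+h^{3/16}.
\]
Furthermore, $\Phi_\theta$ is an eigenfunction of $H_A-(\nabla^*S(A+a),q)$, and therefore
\[
|\cC_{A,\varphi}(\Phi_\theta)|\le\norm{\nabla^*S(A+a)}_h\sup\norm{D\varphi}_h\lesssim M\tau^2h^{3/16}.
\]
Inserting these bounds in \eqref{eq:affine}, we obtain
\[
\big|c+\theta\norm{\nabla\psi}_h^2\big|\le CM\big(\theta^2\norm{\nabla\psi}_h^2+\tau^{-1}\big).
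\]
The choice $\theta=0$ gives $|c|\lesssim M/\tau$. The choice $\theta=c_1/M$, with $Cc_1\le1/2$, then gives $\norm{\nabla\psi}_h\lesssim M\tau^{-1/2}$. Hence the affine term in \eqref{eq:affine} is $O(M\tau^{-1/2})$ on bounded states.
\end{proof}

\section{Convergence}\label{sec:convergence}
We return to the setting of Theorem~\ref{thm:main}. All the quantities involved are continuous in the energy norm, so we may assume that $\Psi_0$ is a Schwartz function with $\cH(0)\le2\eta$. We pass to the frame of the macroscopic solution by setting
\[
\Phi(t,q)=e^{-i(\bar p(t),q)}\,\Psi(t,q+\bar q(t)).
\]
Then $\cH(t)=\cH_{A(t)}(\Phi(t))$ and $\cF(t)=\cF_{A(t),G(t)}(\Phi(t))$. Since $h\partial_t\bar q=\bar p$,
\begin{equation}\label{eq:frame}
ih\,\partial_t\Phi=\Big(H_{A(t)}+h(\partial_t\bar p,q)-\tfrac12\norm{\bar p}^2\Big)\Phi .
\end{equation}

The bounds $\cH(0)\le2$, $V(F)\ge|F|^2/4-C$ and $|E_N(0)|\lesssim N^d$ imply $\av{H}\lesssim N^d$. By conservation of energy, $\Phi(t)$ is a bounded state for all $t\le T$, for a suitable $C_*$. Since $u\in C^3$, the fields $A(t)$ and $G(t)$ are regular and uniformly Lipschitz in $t$. In particular, the left sides in Theorem~\ref{thm:main} and Proposition~\ref{prop:key} are $O(1)$. We may therefore assume that $\eta$ is small, and so that $N$ is large.

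\begin{lemma}[Increment identity]\label{lem:increment}
With the residual $\rho=\partial_t\bar p+h^{-1}\nabla^*\sigma'(A)$, we have
\[
\frac{d\cH}{dt}=\cF-(\rho,\av{p}-\bar p)_h=\cF+O(h).
\]
\end{lemma}
\begin{proof}
We differentiate \eqref{eq:taylor}. As $\av{H}$ is constant, this gives
\[
\frac{d\cH}{dt}=-(\partial_t\bar p,\av{p}-\bar p)_h-(\bar p,\partial_t\av{p})_h-(\sigma''(A)G,\av{\nabla q}-A)_h-(\sigma'(A),\partial_t\av{\nabla q})_h .
\]
By \eqref{eq:ehrenfest}, the second term equals $(G,\av{V'(\nabla q)})_h$, and the fourth equals
\[
-(h^{-1}\nabla^*\sigma'(A),\av{p}-\bar p)_h-(\sigma'(A),G)_h .
\]
This proves the identity. Because $u\in C^3$ and $\sigma'''$ is bounded, $-h^{-1}\nabla^*\sigma'(A)$ differs by $O(h)$ from the values of $\dv_y\sigma'(\nabla_yu)$ on the grid. Equation \eqref{NE} thus gives $\norm{\rho}_h\lesssim h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
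Take $\tau=\eta^{-2}\le h^{-1/16}$ and $M=\sqrt{\log\tau}$. Divide $[0,t]$ into $O(h^{-1/2})$ intervals of length at most $h^{1/2}$. On one such interval $I=[t_0,t_1]$, let $\varphi$ be given by Proposition~\ref{prop:consistency} for $A(t_0)$ and $G(t_0)$. By \eqref{eq:frame} and \eqref{eq:lip}, we have on $I$
\[
h^{d+1}\frac d{dt}\av{J_\varphi}_{\Phi}=\cC_{A(t_0),\varphi}(\Phi)+O(M\tau^2h^{1/2}).
\]
Moreover, $h^d|\av{J_\varphi}_\Phi|\le e(\Phi)^{1/2}\sup\norm{D\varphi}_h\lesssim M\tau^2$. The integral of $\cC_{A(t_0),\varphi}(\Phi)$ over $I$ is therefore $O(M\tau^2h)$. Proposition~\ref{prop:consistency} and \eqref{eq:lip} now yield
\[
\Big|\int_I\cF\Big|\lesssim M\int_I\big(|\cH|+\eta\big)+M\tau^2h .
\]
We sum over the intervals and use $\tau^2h^{1/2}\le h^{3/8}\le\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:coer1}, $\cH(t)\ge-Ch^{3/8}\ge-C\eta$. Together with Lemma~\ref{lem:increment} and Proposition~\ref{prop:key}, this gives
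\[
|\cH(t)|\le C\sqrt{\log(2/\eta)}\,\Big(\eta+\int_0^t|\cH(t')|\,dt'\Big).
\]
Gronwall's lemma implies \eqref{eq:main1}. Proposition~\ref{prop:coercive}, applied to $\Phi(t)$, then shows that
\[
\big\langle\norm{\cA_\ell(p-\bar p)}_h^2+\norm{\cA_\ell(\nabla q-A)}_h^2\big\rangle\lesssim\eta_*+\ell^{-d}.
\]
Finally, $(\cA_\ell\bar p)_x$ and $(\cA_\ell A)_x$ differ from $\partial_tu(t,hx)$ and $\nabla_yu(t,hx)$ by $O(h\ell)$, which proves \eqref{eq:main2}.
\end{proof}

\appendix
\section{Well-posedness of the macroscopic problem}
For $F_1,\dots,F_m\in\M$, let $\delta^m=\delta_{F_1}\cdots\delta_{F_m}$, where $\delta_{F'}f(F)=f(F+F')-f(F)$.

\begin{lemma}\label{lem:reg}
If $g$ is smaller than a universal constant, then $F\mapsto s_N(F)-F$ is $2g$-Lipschitz and $|\delta^ms_N|\lesssim|F_1|\cdots|F_m|$ for $1\le m\le d+5$, uniformly in $N$.
\end{lemma}
\begin{proof}
For each $F$, start the diffusion associated with $A\equiv F$ at the origin, using the same $B$. Let $y^F=F+\nabla X^F$. By Lemma~\ref{lem:integral},
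\[
y^F=F+r^0-\cT[U'(y^F)],
\]
where $r^0$ does not depend on $F$. Set $p_m=2(d+5)/m$ and $\norm{f}_{(m)}=\sup_j\norm{f}_{j,\infty,p_m}$. These norms of $y^F$ are finite. By Lemma~\ref{lem:whitney}, $\cT$ is bounded in each of them by a universal constant $C_2$. We require $C_2g\le1/2$. Then $\norm{\delta^1y}_{(1)}\le2|F_1|$ and $\norm{\delta^1U'(y)}_{(1)}\le2g|F_1|$.

For $m\ge2$, we use repeatedly the integral form of the mean value theorem and the product rule for differences. They bound $|\delta^mU'(y)|$ by $g|\delta^my|$ plus a finite sum of terms of the form $C\prod_i|\delta^{m_i}y|$. Each product has at least two factors, which are evaluated at shifted values of $F$ and whose increments form a partition of $F_1,\dots,F_m$. Since $\sum_i1/p_{m_i}=1/p_m$, H\"older's inequality and induction on $m$ give
\[
\norm{\delta^my}_{(m)}+\norm{\delta^mU'(y)}_{(m)}\lesssim|F_1|\cdots|F_m| .
\]
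The lemma follows, because $s_N(F)-F$ is the limit of $\E U'(y_x^F(t))$ as $t\to\infty$, for every $x$.
\end{proof}

\begin{corollary}\label{cor:wp}
If $g\le g_0$, then for all smooth initial data on $\T^d$ there are $T>0$ and a solution $u\in C^3([0,T]\times\T^d)$ of \eqref{NE}.
\end{corollary}
\begin{proof}
In the variables $(F,v)=(\nabla_yu,\partial_tu)$, equation \eqref{NE} reads $\partial_tF=\nabla_yv$, $\partial_tv=\dv_y\sigma'(F)$. By Proposition~\ref{prop:lda}, this system has $C^{d+3}$ coefficients and the positive symmetrizer $\operatorname{diag}(\sigma''(F),\mathrm{Id})$. Quasilinear symmetric hyperbolic systems are locally solvable in $C([0,T];H^m)$ for integers $m>d/2+1$ when the coefficients are of class $C^{m+1}$; see \cite{Kato}. We take $m=\lfloor d/2\rfloor+3$, so that $H^m\subset C^2$, and recover the time derivatives from the equation.
\end{proof}

\section{Proofs of the auxiliary lemmas}\label{app:aux}
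\begin{proof}[Proof of Lemma~\ref{lem:virial}]
Both sides are continuous on the Schwartz space, so we may take $\Phi\in C_c^\infty$. Integrating by parts gives the usual virial formula
\[
\av{i[K,J_\varphi]}_\Phi=\int D^2\varphi(D\Phi,D\bar\Phi)-\Big(\tfrac14\Delta^2\varphi+(D\cV,D\varphi)\Big)|\Phi|^2\,dq .
\]
Expanding $a=D\Phi+\Phi DW$ and integrating the cross term by parts, we also have
\[
\int D^2\varphi(a,\bar a)=\int D^2\varphi(D\Phi,D\bar\Phi)+\Big(D^2\varphi(DW,DW)-(D\Delta\varphi,DW)-D^2\varphi:D^2W\Big)|\Phi|^2 .
\]
On the other hand, $L(DW)=-D\cV$ implies
\[
L^2\varphi=\tfrac14\Delta^2\varphi+(D\cV,D\varphi)+D^2\varphi(DW,DW)-(D\Delta\varphi,DW)-D^2\varphi:D^2W .
\]
These three formulas give the identity, and \eqref{eq:gs} gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:whitney}]
\emph{Kernel bounds.} Let $P$ be a product of $\nu\in\{1,2\}$ factors, each of which is a first-order difference or $\omega$. The kernel of $Pe^{-t\omega}$ satisfies
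\begin{equation}\label{eq:kernel}
|Pe^{-t\omega}(x)|\lesssim(1+t+|x|)^{-d-\nu}.
\end{equation}
Indeed, $\omega$ has symbol $2(\sum_i\sin^2(k_i/2))^{1/2}$. Decompose the symbol of $Pe^{-t\omega}$ smoothly into pieces supported where $|k|\sim2^{-l}$, $l\ge0$. By integration by parts, the $l$-th piece has a kernel on $\Z^d$ bounded by
\[
C2^{-l(d+\nu)}e^{-ct2^{-l}}(1+2^{-l}|x|)^{-d-3}.
\]
Only the pieces with $2^l\lesssim N$ meet the nonzero frequencies of $\Lambda$, and for these the bound survives periodization. Summing over $l$ gives \eqref{eq:kernel}.

\emph{Boundedness in $L^p$.} Consider the kernel $\mathbf 1_{t>0}\nabla e^{-t\omega}(x)$ on $\R\times\Lambda$, a space whose doubling constant is bounded uniformly in $N$. Its symbol has components $(e^{ik_i}-1)/(i\theta+\omega(k))$, which are bounded by one. The kernel is bounded, and its jump at $t=0$ is supported in $|x|\le1$. Hence \eqref{eq:kernel} implies H\"ormander's condition. By the Calder\'on--Zygmund theorem on spaces of homogeneous type \cite{CW}, the convolution with this kernel and its adjoint are bounded on $L^p(\R\times\Lambda)$, uniformly in $N$. Conditional expectations are contractions, so \eqref{eq:T} gives
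\begin{equation}\label{eq:Lp}
\E\int_0^\infty\sum_x|\cT f|^p\,dt\le C(p,d,n)\,\E\int_0^\infty\sum_x|f|^p\,dt .
\end{equation}

\emph{Localization.} Fix $j$ and $x$, and write $f=f'+f''$, where $f'$ is the restriction of $f$ to $(I_{j-1}\cup I_j\cup I_{j+1})\times\{|y-x|\le2^{j+1}\}$. By \eqref{eq:Lp}, $(\cT f')_{j,p}(x)$ is controlled by a bounded number of terms $f_{i,p}(x+z)$, with $|i-j|\le1$ and $z$ independent of $x$. Their $\ell^m$ norms obey the required estimate.

Next, \eqref{eq:T}, \eqref{eq:kernel} and Minkowski's inequality give
\[
\big(\E|\cT f''(t,x')|^p\big)^{1/p}\lesssim\int_0^\infty\sum_y\frac{\min(t,t'')\,(\E|f''(t'',y)|^p)^{1/p}}{(1+|t-t''|+|x'-y|)^{d+2}}\,dt'' .
\]
Let $t\in I_j$, $|x'-x|\le2^j$ and $t''\in I_i$. On the support of $f''$ we have $1+|t-t''|+|x'-y|\gtrsim2^{\max(i,j)}+|x-y|$. The last expression changes by a bounded factor when $y$ moves by $2^i$. Averaging in $y$ and using Jensen's inequality, we find
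\[
(\cT f'')_{j,p}(x)\lesssim\sum_i2^{\min(i,j)+i}\sum_y\big(2^{\max(i,j)}+|x-y|\big)^{-d-2}f_{i,p}(y).
\]
Young's inequality in $\ell^m(\Lambda)$ completes the proof, since $2^{\min(i,j)+i-2\max(i,j)}=\gamma_{j-i}$.
\end{proof}

\end{document}
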